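# The extremal process of time-inhomogeneous branching random walks with arbitrary profiles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limiting extremal process of a branching random walk whose reproduction law depends on time. Continuity of the environment is required only at the two ends of the time interval. The limit is a decorated Poisson process whose random intensity is built from a martingale limit and a positive stable variable. It depends on the interior of the environment through two numbers only. In particular, we obtain the extremal process of variable speed branching Brownian motion, and of the continuous random energy model, for every speed function that is regular at 0 and 1. The main tool is a Harnack inequality for the tail of the maximum, whose proof needs only the first order of the maximum.

## 1. Introduction

### 1.1 Known results

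The first order of the maximum is known for general time profiles: see Bovier and Kurkova [BK] for the continuous random energy model (CREM), and Mallein [M2] for branching random walks. The second order is logarithmic for piecewise constant profiles [M1] and can be of order $n^{1/3}$ for smooth ones [FZ, M2]. Fang [Fa] proved tightness around the median for a class of such walks.

Convergence in law has been proved for special shapes of the profile.

- **Two speeds.** Bovier and Hartung [BH1] found the extremal process of two-speed branching Brownian motion (BBM). Luo [L2] found it for two-speed branching random walks in the slow and fast regimes, and made a conjecture for the mean regime. Chataignier and Luo [CL] proved convergence of the maximum in the mean regime.
- **Weak correlations.** Bovier and Hartung [BH2] treated BBM with a speed function strictly below the diagonal. Certain speed functions tending to the diagonal are treated in [ABGH].
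- **Decreasing variance.** For BBM with smooth, strictly decreasing variance, Maillard and Zeitouni [MZ] proved convergence of the maximum, around a centring known up to $O(1)$.

To my knowledge, the extremal process was not known for strictly concave speed functions or for general ones. For non-Gaussian walks with a general profile, even convergence of the maximum was not known. We solve these problems together.

### 1.2 Setting

A *reproduction law* is the law of a finite, non-empty family of displacements $(\ell_i)_{i\le N}$, which may be dependent. It is *non-lattice* if no set $x+d\mathbb Z$ almost surely contains all the $\ell_i$. Put
$$\kappa(\theta)=\log\mathbb E\sum_i e^{\theta\ell_i},\qquad h(\theta)=\theta\kappa'(\theta)-\kappa(\theta).$$
Fix $\Theta=[a,b]\subset(0,\infty)$ and a small $c_0>0$. Let $\mathcal R$ be the class of laws such that

- $\mathbb E(\sum_i e^{\theta\ell_i})^2\le 1/c_0$ for $0\le\theta\le b+c_0$;
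- $\kappa\ge-1/c_0$ and $\kappa''\ge c_0$ on $\Theta$;
- $h$ has a zero $\theta^*\in[a+c_0,b-c_0]$.

For each $n$ we are given laws $\mathcal L_{n,1},\dots,\mathcal L_{n,n}$. The walk starts with one particle at $0$, and generation $j-1$ reproduces according to $\mathcal L_{n,j}$. Write $V(u)$ for the position of $u$ and $M_n=\max_{|u|=n}V(u)$. We omit $n$ from the notation $\kappa_j,h_j,\theta_j^*$. Our assumption on the two ends is the following.

**(E)** For some $\delta_0>0$ and all large $n$, the first and last $\delta_0n$ laws belong to $\mathcal R$. There are non-lattice $\mathcal L_-,\mathcal L_+\in\mathcal R$ such that, whenever $j_n=o(n)$, we have $\mathcal L_{n,j_n}\to\mathcal L_-$ and $\mathcal L_{n,n+1-j_n}\to\mathcal L_+$ weakly, as laws of finite point measures.

Let $\alpha\le\beta$ be numbers in $(a,b)$ with $\alpha\le\theta_-^*$ and $\beta\ge\theta_+^*$. The limit is built from three independent objects.

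- $W$ comes from the homogeneous walk with law $\mathcal L_-$. It is the additive martingale limit with parameter $\alpha$ if $\alpha<\theta_-^*$, and the derivative martingale limit if $\alpha=\theta_-^*$.
- $\Xi$ is positive stable, with $\mathbb Ee^{-s\Xi}=\exp(-s^{\alpha/\beta})$. Thus $\Xi=1$ if $\alpha=\beta$.
- $\mathcal D$ is a point process with maximum $0$, coming from the homogeneous walk with law $\mathcal L_+$. It is Madaule's decoration if $\beta=\theta_+^*$, and Luo's large deviation decoration with parameter $\beta$ if $\beta>\theta_+^*$.

The definitions are recalled in Section 2.2. Given $W$ and $\Xi$, take a Poisson process with intensity
$$W^{\beta/\alpha}\,\Xi\;\beta e^{-\beta x}\,dx .$$
Replace each atom $x$ by an independent copy of $x+\mathcal D$, and call the result $\mathcal E$. Then
$$F(x):=\mathbb P(\max\mathcal E\le x)=\mathbb E\exp(-We^{-\alpha x}).$$
Let $m_n=\inf\{x:\mathbb P(M_n\le x)\ge F(0)\}$. The conclusion of our theorems is
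$$\Big(\sum_{|u|=n}\delta_{V(u)-m_n},\ M_n-m_n\Big)\longrightarrow(\mathcal E,\max\mathcal E)\quad\text{in law},\tag{$\star$}$$
with the vague topology on point measures.

### 1.3 Results

**Theorem 1.1.** *Assume (E), and that all the laws belong to $\mathcal R$. Let $\theta^*[i,k]$ be the zero of $h_i+\dots+h_k$. If*
$$\alpha_n:=\min_{k\le n}\theta^*[1,k]\to\alpha,\qquad \beta_n:=\max_{k\le n}\theta^*[k,n]\to\beta,$$
*then $(\star)$ holds.*

The sequences $\alpha_n,\beta_n$ are bounded, so the theorem describes all subsequential limits. It applies to $\mathcal L_{n,j}=\mathcal L_{j/n}$ for every piecewise continuous profile $s\mapsto\mathcal L_s\in\mathcal R$ that is continuous and non-lattice at $0$ and $1$. In that case $\alpha_n$ and $\beta_n$ converge, by Riemann sums.

For the Gaussian models, let $A:[0,1]\to[0,1]$ be non-decreasing with $A(0)=0$ and $A(1)=1$. Let $\hat A$ be its least concave majorant. Consider the centred Gaussian field on the leaves of a tree of height $t$ with covariance $tA(d/t)$, where $d$ is the height of the last common ancestor. For the CREM the tree is binary, and we put $\omega=\log2$. For variable speed BBM it is a Yule tree of rate one, and $\omega=1$.

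**Theorem 1.2.** *Suppose that $A$ is $C^1$ near $0$ and near $1$, with $A'(0)>0$ and $A'(1)>0$. Then $(\star)$ holds for both models as $t\to\infty$, with*
$$\alpha=\sqrt{2\omega/\hat A'(0)},\qquad\beta=\sqrt{2\omega/\hat A'(1)}.$$
*Here $\mathcal L_-$ and $\mathcal L_+$ are the time-one laws of the homogeneous models with variances $A'(0)$ and $A'(1)$.*

The function $A$ may have jumps, flat parts and strictly concave parts, and its contact set with $\hat A$ is unrestricted. Both theorems follow from the next one, in which the interior laws enter only through a law of large numbers.

**(L)** There are $0<\vartheta_{n,1}\le\dots\le\vartheta_{n,n}$ such that $\vartheta_{n,j_n}\to\alpha$ and $\vartheta_{n,n+1-j_n}\to\beta$ whenever $j_n=o(n)$, and
$$v_n:=\sum_{j=1}^n\frac{\kappa_j(\vartheta_j)}{\vartheta_j}<\infty,\qquad \frac{M_n-v_n}{n}\to0\ \text{ in probability.}$$

**Theorem 1.3.** *Let $\alpha,\beta$ be as in Section 1.2. Then (E) and (L) imply $(\star)$.*

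**Scope.** We centre by a quantile and do not expand $m_n$ beyond $v_n+o(n)$; the next term is not universal. When the maximum is known to converge around an explicit centring, that centring differs from $m_n$ by a convergent sequence. For instance, Theorem 1.1 and [CL] give the extremal process in Luo's mean regime, with the conjectured centring and with the decoration in Madaule's form. Our moment assumptions are stronger than those of [L2, CL], and we exclude degenerate variances at the two ends.

**Method.** Section 3 sets up an induction over dyadic time scales. At the initial end it gives a Harnack inequality, from which we identify the law of the maximum (Section 4). At the final end it localises the ancestors of extremal particles (Section 5), from which we identify the decoration (Section 6).

The idea of studying tail ratios without knowing the centring goes back to Bramson and Zeitouni [BZ]. In Section 6.2 we control particles far below the tip by running the dynamics forward, an idea of Chen, Garban and Shekhar [CGS]. The moment identities there are in the spirit of [BBD].

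## 2. Tools

### 2.1 Operators

Constants $c,C>0$ may change from line to line. Write $\chi=\mathbf 1_{(0,\infty)}$ and $\phi^y=\phi(\cdot+y)$. For a reproduction law and $\phi:\mathbb R\to[0,1]$, put
$$T\phi(x)=1-\mathbb E\prod_i(1-\phi(x+\ell_i)),\qquad L\phi(x)=\mathbb E\sum_i\phi(x+\ell_i).$$
Both operators are monotone and commute with translations. With $\Sigma=\sum_i\phi(x+\ell_i)$,
$$0\le(L-T)\phi(x)\le\mathbb E\min(\Sigma,\Sigma^2).\tag{2.1}$$
We write $T_j,L_j$ for the operators of $\mathcal L_{n,j}$.

Under $\mathbb P_\theta$, let $(S_k)$ be the random walk with step law $e^{\theta x-\kappa(\theta)}\,\mathbb E\sum_i\delta_{\ell_i}(dx)$. Then
$$L^k\phi(x)=e^{\theta x+k\kappa(\theta)}\,\mathbb E_\theta\big[e^{-\theta(x+S_k)}\phi(x+S_k)\big].\tag{2.2}$$
These step laws have exponential tails, uniformly over $\mathcal R$ and $\theta\in\Theta$. So $\kappa,\kappa',\kappa''$ are uniformly bounded on $\Theta$, and $c\le h'\le C$ there. Also $\kappa(0)\ge-h(a)>0$, so the population of a homogeneous walk tends to infinity.

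### 2.2 Quoted results

Let $\mathcal L\in\mathcal R$ be non-lattice. Write $\bar V$ and $\bar M_r$ for the positions and maximum of the homogeneous walk, and put $q_r=r\kappa'(\theta^*)-\frac3{2\theta^*}\log r$.

**(K1)** [Ai, Mad] The derivative martingale $\sum_{|u|=r}(r\kappa(\theta^*)-\theta^*\bar V(u))e^{\theta^*\bar V(u)-r\kappa(\theta^*)}$ converges a.s. to some $Z\in(0,\infty)$. The process $\sum_{|u|=r}\delta_{\bar V(u)-q_r}$ converges in law, jointly with its maximum, to a decorated Poisson process with intensity $C_*Z\theta^*e^{-\theta^*x}dx$, where $C_*>0$. Its decoration, normalised to have maximum $0$, is Madaule's decoration.

**(K2)** [Hu, Lemma 4.4; M3, Theorem 4.1] For $y\ge0$, $\mathbb P(\bar M_r>q_r+y)\le C(1+y)e^{-\theta^*y}$. The reverse bound, with a constant $c>0$, holds for large $r$ and $0\le y\le4\sqrt r$.

**(K3)** [L1] Let $\theta^*<\beta<b$. Then $\sqrt r\,e^{rh(\beta)}\,\mathbb P(\bar M_r\ge r\kappa'(\beta))$ has a positive finite limit. Conditionally on this event, $(\sum_{|u|=r}\delta_{\bar V(u)-\bar M_r},\ \bar M_r-r\kappa'(\beta))$ converges in law to $(\mathcal D,\mathbf e)$, where $\mathbf e$ is exponential of rate $\beta$ and independent of $\mathcal D$. This $\mathcal D$ is Luo's decoration.

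**(K4)** [Bi, ABM] For $0<\alpha<\theta^*$, the additive martingale $\sum_{|u|=r}e^{\alpha\bar V(u)-r\kappa(\alpha)}$ converges a.s. to some $W\in(0,\infty)$. For $\alpha=\theta^*$ put $W=Z$. In both cases, the $(0,\infty)$-valued solutions of
$$Y\overset d=\sum_ie^{\alpha\ell_i-\kappa(\alpha)}Y_i,$$
with $Y_i$ independent copies of $Y$, are in law the constant multiples of $W$.

**(K5)** [De] Suppose $G_j(y)\ge0$ is measurable and locally bounded on $\mathbb Z\times\mathbb R$, and $G_j=LG_{j+1}$ for all $j$. Then there is a measure $\nu$ such that $G_j(y)=\int e^{\theta y-j\kappa(\theta)}\nu(d\theta)$ almost everywhere. This is Deny's theorem on the group $\mathbb Z\times\mathbb R$. It applies because the possible steps $(1,\ell_i)$ generate a dense subgroup.

**(K6)** [St] Let $\varphi_s$ be the centred Gaussian density of variance $s$. For each $\zeta>0$, uniformly in $\theta\in\Theta$ and $y\in\mathbb R$,
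$$\mathbb P_\theta(S_k\in(y,y+\zeta])=\zeta\,\varphi_{k\kappa''(\theta)}(y-k\kappa'(\theta))+o(k^{-1/2}).$$
In particular $\mathbb P_\theta(S_k\in(y,y+1])\le C/\sqrt{k+1}$.

### 2.3 Two moment bounds

Both lemmas concern a walk with $k$ generations and use standard techniques.

**Lemma 2.1.** *Let $0<\theta\le\vartheta_1\le\dots\le\vartheta_k\le\theta'$ and $X=(\sum_{|u|=k}e^{\theta'V(u)})^{1/\theta'}$. Then*
$$\mathbb EX^\theta\le\exp\Big(\theta\sum_{j\le k}\kappa_j(\vartheta_j)/\vartheta_j\Big).$$
*In particular, the same bound holds for $\mathbb Ee^{\theta M_k}$.*

*Proof.* Let $X_i$ be the corresponding variables for the subtrees of the children of the root. Since $\vartheta_1\le\theta'$, we have $X^{\vartheta_1}\le\sum_ie^{\vartheta_1\ell_i}X_i^{\vartheta_1}$. Hence
$$\|X\|_\theta\le\|X\|_{\vartheta_1}\le e^{\kappa_1(\vartheta_1)/\vartheta_1}\|X_1\|_{\vartheta_1}.$$
Conclude by induction. ∎

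**Lemma 2.2.** *Let the laws be in $\mathcal R$ and let $\theta_1,\dots,\theta_k\in\Theta$. Put $H_j=\sum_{i\le j}h_i(\theta_i)$ and $y=\sum_{i\le k}\kappa_i'(\theta_i)$. There are $C,\Lambda$, depending only on $\mathcal R$, such that for every non-decreasing $\psi:\mathbb R\to[0,1]$,*
$$\frac1{T_1\cdots T_k\psi(x)}\le C\sum_{j=0}^{k-1}e^{H_j+\Lambda j^{2/3}}+\frac{Ce^{H_k+\Lambda k^{2/3}}}{\psi(x+y)}.$$

*Proof.* We may assume $q:=\psi(x+y)>0$. Write $u_i$ for the ancestor of $u$ in generation $i$, and put
$$\pi(u)=\exp\sum_{i\le|u|}\big(\theta_i(V(u_i)-V(u_{i-1}))-\kappa_i(\theta_i)\big).$$
Call $u$ of generation $k$ *good* if $V(u)\ge y$ and $\pi(u_j)\le e^{H_j+\Lambda j^{2/3}}$ for all $j\le k$.

Weighting paths by $\pi$ gives a random walk with independent tilted steps. Under this law, $V(u)-y$ and $\log\pi(u_j)-H_j$ are sums of independent centred variables. A centred variable $Y$ satisfies $\mathbb P(Y\ge0)\ge(\mathbb EY^2)^2/(4\mathbb EY^4)$, so the first condition has probability at least $c$. By Markov's inequality for eighth moments, the second fails with probability at most $C\Lambda^{-8}\sum_jj^{-4/3}$. So $\mathbb E\sum_{u\text{ good}}\pi(u)\ge c/2$ for large $\Lambda$.

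Let $B_u$ be independent Bernoulli variables of mean $q$, and let $X=q^{-1}\sum_{u\text{ good}}\pi(u)B_u$. Then $\mathbb P(X>0)\le T_1\cdots T_k\psi(x)$. The diagonal terms of $\mathbb EX^2$ total at most $q^{-1}e^{H_k+\Lambda k^{2/3}}$. Pairs whose last common ancestor $z$ is in generation $j<k$ contribute at most
$$C\,\mathbb E\sum_{|z|=j}\pi(z)^2\,\mathbf 1\{\pi(z)\le e^{H_j+\Lambda j^{2/3}}\}\le Ce^{H_j+\Lambda j^{2/3}}.$$
Finally use $\mathbb P(X>0)\ge(\mathbb EX)^2/\mathbb EX^2$. ∎

## 3. Nested cones

In Sections 3–6 we assume the hypotheses of Theorem 1.3. This section treats both ends at once.

- At the initial end, put $\gamma=\alpha$ and $\theta^*=\theta_-^*$, and consider the first $k$ laws.
- At the final end, put $\gamma=\beta$ and $\theta^*=\theta_+^*$, and consider the last $k$ laws.

Let $K_k$ be the sum of the $\kappa_j$ over these $k$ laws, and let $H_k(\theta)=\theta K_k'(\theta)-K_k(\theta)$. Let $\mathbf T_k$ be $T_1\cdots T_k$ or $T_{n-k+1}\cdots T_n$, respectively.

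We choose parameters in the following order.

1. $B$ is a large constant depending only on $\mathcal R$.
2. $\varepsilon>0$ is so small that $[\gamma-3\varepsilon,\gamma+3\varepsilon]$ lies in $\Theta$, and excludes $\theta^*$ unless $\gamma=\theta^*$.
3. $\rho=\min\{\varepsilon/4,\ c_0\varepsilon^2/(100B)\}$.
4. $\delta\le\delta_0$ is so small that, for large $n$, the $\delta n$ laws at the chosen end satisfy $|\theta_j^*-\theta^*|\le\rho/4$ and $|\vartheta_j-\gamma|\le\rho$.

The last choice is possible by (E) and (L), since weak convergence within $\mathcal R$ implies convergence of $\kappa$, $\kappa'$ and $\theta^*$. Define
$$J_k=\{\theta:|\theta-\gamma|\le\tfrac\varepsilon2(1+k^{-1/8})\},\qquad\Gamma_k=K_k'(J_k),$$
$$I_k(y)=\max_{\theta\in J_k}(\theta y-K_k(\theta)),\qquad E_k(\theta)=Bk^{2/3}+B\rho k\,\mathbf 1\{|\theta-\gamma|\le\rho\}.$$
Here $E_k$ is the error that we allow at scale $k$. Part (a) below shows that the gap between $J_{2k}$ and $J_k$ absorbs it.

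**Lemma 3.1.** *There are $k_0$ and $C_\rho\ge1$, depending only on $\varepsilon$ and $\mathcal R$, such that the following hold for large $n$ and $k_0\le k\le\delta n$.*

*(a) If $y\notin\Gamma_k$ and $\theta\in J_{2k}$, then $\theta y-K_k(\theta)+E_{2k}(\theta)\le I_k(y)-k^{2/3}$.*

*(b) If $\rho/2\le|\theta-\gamma|\le2\varepsilon$ and $\psi:\mathbb R\to[0,1]$ is non-decreasing, then*
$$\frac1{\mathbf T_k\psi(x)}\le C_\rho+\frac{e^{H_k(\theta)+2\Lambda k^{2/3}}}{\psi(x+K_k'(\theta))}.$$

*(c) If $|\theta-\gamma|\le\rho$, then $|\theta\sum_j\kappa_j(\vartheta_j)/\vartheta_j-K_k(\theta)|\le B\rho k/3$, where the sum is over the $k$ laws.*

*Proof.* (a) The function $\theta\mapsto\theta y-K_k(\theta)$ is monotone on $J_k$, with second derivative at most $-c_0k$. So it lies below its maximum on $J_k$ by at least $\frac{c_0}2k\operatorname{dist}(\theta,\partial J_k)^2$. This gap is at least $c\varepsilon^2k^{3/4}$ for all $\theta\in J_{2k}$. If $|\theta-\gamma|\le\rho$, it is at least $c_0\varepsilon^2k/32\ge3B\rho k$. In both cases it exceeds $E_{2k}(\theta)+k^{2/3}$ for large $k$.

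(b) By the choice of $\delta$, either $h_j(\theta)\le-c\rho$ for all $k$ laws, or $h_j(\theta)\ge0$ for all of them. Apply Lemma 2.2 with constant tilt $\theta$. Its first sum is bounded by a constant depending on $\rho$ in the first case, and by $ke^{H_k(\theta)+\Lambda k^{2/3}}$ in the second.

(c) The functions $\kappa_j(\theta)/\theta$ are uniformly Lipschitz on $\Theta$. ∎

We may enlarge $k_0$ below, still depending only on $\varepsilon$ and $\mathcal R$.

## 4. The maximum

Let $M^{(j)}$ be the maximal displacement, in generation $n$, of the descendants of one particle of generation $j$. Put
$$w_j(x)=\mathbb P(x+M^{(j)}>0)=T_{j+1}\cdots T_n\chi(x).$$
These functions are non-decreasing and left-continuous.

**Proposition 4.1 (Harnack inequality).** *For small $\varepsilon>0$ there are $C_\varepsilon$ and $p_0\in(0,\frac12]$, depending only on $\varepsilon$ and $\mathcal R$, with the following property. For each fixed $j$ there is $\eta>0$ such that, for all large $n$, all $x$, and $e^{-\eta n}\le p\le p_0$,*
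$$w_j(x)\le p\quad\Longrightarrow\quad w_j(x+y)\le C_\varepsilon\,p\,e^{\alpha y+\varepsilon|y|}\quad\text{for all }y\in\mathbb R.$$

*Proof.* We have $M_n=\max_{|u|=j}(V(u)+M_u^{(j)})$ with independent copies $M_u^{(j)}$, and generation $j$ converges in law. So deleting the first $j$ laws preserves (E) and (L), and it suffices to treat $j=0$.

Use Section 3 at the initial end. Put $p_0=1/(2C_\rho)$, suppose $w_0(x)\le p$, and let $f_k(y)=w_k(x+y)/p$. We claim that for all powers of two $k\in[k_0,\delta n]$,
$$f_k(y)\le\sup_{\theta\in J_k}\exp\big(\theta y-K_k(\theta)+E_k(\theta)\big)\quad\text{for all }y.\tag{4.1}$$

*Inside the cone.* Let $y=K_k'(\theta)$ with $\theta\in J_k$. If $|\theta-\alpha|\ge\rho/2$, apply Lemma 3.1(b) to $w_0=\mathbf T_kw_k$. Since $C_\rho\le1/(2p)$, this gives
$$f_k(y)\le2e^{H_k(\theta)+2\Lambda k^{2/3}}.$$
If $|\theta-\alpha|<\rho/2$, use monotonicity of $f_k$ and the bound at $\alpha+\rho/2$, at the cost of a factor $e^{C\rho k}$. In both cases $f_k(y)\le e^{H_k(\theta)+E_k(\theta)}$. Thus (4.1) holds on $\Gamma_k$.

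*The largest scale.* Let $k\in(\delta n/2,\delta n]$ and $\theta=\vartheta_k$. Markov's inequality, Lemma 2.1 and Lemma 3.1(c) give
$$w_k(x+y)\le\exp\big(\theta y-K_k(\theta)+\theta(x+v_n)+B\rho k/3\big).$$
Since $w_0(x)\le\frac12$, (L) gives $x+v_n\le o(n)$, uniformly in such $x$. With $\eta=B\rho\delta/6$ we have $1/p\le e^{B\rho k/3}$. This proves (4.1) for this $k$.

*From $2k$ to $k$.* Take a grid $\mathcal G\subset J_{2k}$ with mesh at most $1/k$ and $O(k)$ points, containing $\alpha\pm\rho$ and the endpoints of $J_{2k}$. Between consecutive grid points, $\theta y$ is linear and $K_{2k}$ varies by $O(1)$. So the supremum in (4.1) at scale $2k$ is at most $C$ times the sum over $\mathcal G$. Since $f_k\le L_{k+1}\cdots L_{2k}f_{2k}$,
$$f_k(y)\le C\sum_{\theta\in\mathcal G}\exp\big(\theta y-K_k(\theta)+E_{2k}(\theta)\big).$$
For $y\notin\Gamma_k$, Lemma 3.1(a) bounds this by $Cke^{-k^{2/3}}e^{I_k(y)}\le e^{I_k(y)}$. The case $y\in\Gamma_k$ was treated above, so (4.1) follows by downward induction.

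At the smallest scale $k<2k_0$, (4.1) gives $f_k(y)\le C_\varepsilon(e^{(\alpha-\varepsilon)y}+e^{(\alpha+\varepsilon)y})$. Apply $L_1\cdots L_k$ to finish. ∎

The next lemma turns this inequality into exact asymptotics.

**Lemma 4.2.** *Let $T$ come from a non-lattice law in $\mathcal R$, and let $\gamma\in(a,b)$. For each $j\ge0$ and large $m$, let $g_{m,j}:\mathbb R\to[0,1]$ be non-decreasing, with $g_{m,j}=Tg_{m,j+1}$ and $0<p_m:=g_{m,0}(0)\to0$. Suppose that for each $j$, each $D\ge1$, each small $\varepsilon$, and all large $m$,*
$$g_{m,j}(x)\le Dp_m\quad\Longrightarrow\quad g_{m,j}(x+y)\le C_\varepsilon Dp_m\,e^{\gamma y+\varepsilon|y|}\ \text{ for all }y.$$
*Then $g_{m,j}(y)/p_m\to e^{\gamma y-j\kappa(\gamma)}$ for all $j$ and $y$.*

*Proof.* Choose $z$ with $c:=\mathbb P(\max_i\ell_i\ge-z)>0$. Following one line of descent gives $p_m\ge c^jg_{m,j}(-jz)$. Hence $g_{m,j}(y)/p_m\le C_{j,\varepsilon}e^{\gamma y+\varepsilon|y|}$ for large $m$.

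By Helly's theorem, every subsequence has a further subsequence along which $g_{m,j}/p_m\to G_j$ pointwise for all $j$. By (2.1), $(L-T)g_{m,j+1}(y)=O(p_m^2)$. Dominated convergence therefore gives $G_j=LG_{j+1}$.

Set $G_{-j}=L^jG_0$ and apply (K5). The growth bounds on $G_0$ force $\nu$ to be carried by $\{\gamma\}$. Since each $G_j$ is monotone, the representation holds everywhere. Finally $G_0(0)=1$ fixes the constant. ∎

**Proposition 4.3.** *We have $\mathbb P(M_n-m_n\le x)\to F(x)$ for all $x$. Moreover, for large $n$,*
$$\mathbb P(M_n>m_n+y)\le Ce^{-\alpha y/2}\quad\text{for all }y.\tag{4.2}$$

*Proof.* In this proof, $T,\kappa,\bar V,\bar M$ refer to $\mathcal L_-$.

*Step 1: tightness.* Fix a small $\varepsilon\le\alpha/2$ and put $x_j=\sup\{x:w_j(x)\le p_0\}$. Proposition 4.1 and $w_j\le1$ give $w_j(x_j+y)\le Ce^{\alpha y/2}$. Therefore
$$w_0(x_j+y)\le C_je^{\alpha y/2},\qquad 1-w_0(x_j+y)\le\mathbb E(1-p_0)^{\#\{|u|=j:\,V(u)>-y\}}.$$
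By (E), the upper limit in $n$ of the last expression is arbitrarily small if we take $j$ large and then $y$ large. So, with probability arbitrarily close to one, $M_n$ lies in a deterministic interval of bounded length.

It follows that $M_n-m_n$ is tight. Then $x_0+m_n$ is bounded, which gives (4.2). The same argument shows that $M^{(j)}$ is tight around its median. Since $M_n=\max_{|u|=j}(V(u)+M^{(j)}_u)$, that median is $m_n+O(1)$.

*Step 2: subsequential limits.* Pass to a subsequence along which $M^{(k)}-m_n\to X_k$ in law for every $k$. Put $\bar w_k(x)=\mathbb P(x+X_k>0)$. Then $\bar w_k=T\bar w_{k+1}$.

Proposition 4.1 passes to the limit, first at continuity points and then everywhere by left-continuity:
$$\bar w_k(x)<p\le p_0\quad\Longrightarrow\quad\bar w_k(x+y)\le C_\varepsilon p\,e^{\alpha y+\varepsilon|y|}.$$
The constants do not depend on $k$. In particular $\bar w_k>0$ everywhere. Applying Lemma 4.2 along arbitrary sequences $(k_m,x_m)$, we get for fixed $j$ and $y$
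$$\frac{\bar w_{k+j}(x+y)}{\bar w_k(x)}\to e^{\alpha y-j\kappa(\alpha)}\quad\text{as }\bar w_k(x)\to0,\text{ uniformly in }(k,x).\tag{4.3}$$

*Step 3: $\bar w_k(\bar M_k)\to0$ in probability.* Suppose not. By (K1) there are $p>0$, $z\in\mathbb R$ and an infinite set $\mathcal K$ with $\bar w_k(q_k+z)\ge p$ for $k\in\mathcal K$. Fix $y$, and let $\Omega_y$ be the event that $\bar M_k>q_k+z+y$ for infinitely many $k\in\mathcal K$.

Let $\mathcal F_i$ be generated by the first $i$ generations. Applying (K1) to the subtrees of generation $i$ gives
$$\mathbb P(\Omega_y\mid\mathcal F_i)\ge\lim_k\mathbb P(\bar M_k>q_k+z+y\mid\mathcal F_i)=\mathbb E\big[1-\exp(-C_*Ze^{-\theta^*_-(z+y)})\,\big|\,\mathcal F_i\big].$$
Let $i\to\infty$. Since $Z>0$, Lévy's zero–one law gives $\mathbb P(\Omega_y)=1$.

Thus the non-negative martingale $1-\prod_{|u|=k}(1-\bar w_k(\bar V(u)-y))$ almost surely reaches $[p,1]$. By the maximal inequality, its mean $\bar w_0(-y)$ is at least $p$. This is false for large $y$.

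*Step 4: identification.* Let $Y_k=\sum_{|u|=k}\bar w_k(\bar V(u))$, and let $Y\in[0,\infty]$ be a subsequential limit in law. By (4.3) and Step 3,
$$1-\bar w_j(x)=\lim_k\mathbb E\prod_{|u|=k}\big(1-\bar w_{k+j}(x+\bar V(u))\big)=\mathbb E\exp\big(-Ye^{\alpha x-j\kappa(\alpha)}\big).$$
Since $X_0$ is finite, $0<Y<\infty$ a.s. The identity $\bar w_0=T\bar w_1$ now says that $Y$ solves the equation in (K4). So the distribution function of $X_0$ is a translate of $F$. As $F$ is continuous and strictly increasing, the definition of $m_n$ forces the translation to be zero. ∎

## 5. The last generations

In Sections 5 and 6, unindexed $T,L,\kappa$ refer to $\mathcal L_+$, and $\mathbf T_k=T_{n-k+1}\cdots T_n$. For $\phi:\mathbb R\to[0,1]$ put
$$\Pi_k(\phi)=1-\mathbb E\prod_{|u|=n-k}\big(1-\phi(V(u)-m_n)\big).$$
This is the probability of at least one mark, when the particles of generation $n-k$ are marked independently with probabilities $\phi(V(u)-m_n)$. We have
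$$\Pi_k(\phi)=\Pi_{k+1}(T_{n-k}\phi),\qquad \Pi_k(\mathbf T_k\chi^{-y})=\mathbb P(M_n>m_n+y).$$
For $[0,1]$-valued functions and numbers $t_i\ge1$,
$$\phi\le\sum_it_i\phi_i\quad\Longrightarrow\quad\Pi_k(\phi)\le\sum_it_i\Pi_k(\phi_i).\tag{5.1}$$
Indeed, subadditivity follows by coupling the marks and taking a union bound. Keeping each mark with probability $1/t$ shows that $\Pi_k(\min(1,t\phi))\le t\,\Pi_k(\phi)$.

Define the window $U_r(\varepsilon)=\{x:|x+r\kappa'(\beta)|\le\varepsilon r\}$.

**Proposition 5.1.** *For all $\varepsilon>0$ and $z\in\mathbb R$,*
$$\lim_{r\to\infty}\limsup_{n\to\infty}\Pi_r\big(\mathbf 1_{U_r(\varepsilon)^c}\,\mathbf T_r\chi^z\big)=0.$$

*Proof.* The only properties of $m_n$ that we use are (4.2) and $m_n=v_n+o(n)$. Replacing $m_n$ by $m_n-z$, we may take $z=0$.

Use Section 3 at the final end, and put $\phi_k(x)=\mathbf T_k\chi(x)\,\mathbf 1\{-x\notin\Gamma_k\}$. For large $n$ we have $-\Gamma_r\subset U_r(C\varepsilon)$. It is therefore enough to prove $\lim_r\limsup_n\Pi_r(\phi_r)=0$.

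The first moment bound gives $\mathbf T_k\chi(x)\le e^{-I_k(-x)}$. By Lemma 3.1(a),
$$\phi_k(x)\le\exp\big(\theta x+K_k(\theta)-E_{2k}(\theta)\big)\quad\text{for all }x\in\mathbb R,\ \theta\in J_{2k}.\tag{5.2}$$
Inside the cone we have a matching lower bound:
$$\min\{1,e^{-H_k(\theta)-E_k(\theta)}\}\le2C_\rho\,\mathbf T_k\chi\big(-K_k'(\theta)-k^{2/3}\big)\quad\text{for }\theta\in J_k.\tag{5.3}$$
To see this, put $\theta'=\theta+2k^{-1/3}/c_0$. If $|\theta'-\beta|<\rho/2$, increase $\theta'$ to $\beta+\rho/2$; for large $k$ this happens only when $|\theta-\beta|\le\rho$. Then
$$K_k'(\theta')>K_k'(\theta)+k^{2/3},\qquad H_k(\theta')+2\Lambda k^{2/3}\le H_k(\theta)+E_k(\theta),$$
and Lemma 3.1(b) at $\theta'$ gives (5.3).

For $2k\le\delta n$, let $\tilde\phi=T_{n-2k+1}\cdots T_{n-k}\phi_k$. Where $-x\notin\Gamma_{2k}$, we have $\tilde\phi(x)\le\phi_{2k}(x)$. Where $-x=K_{2k}'(\theta)$ with $\theta\in J_{2k}$, applying the linear operators to (5.2) gives $\tilde\phi(x)\le e^{-H_{2k}(\theta)-E_{2k}(\theta)}$. So (5.3) at scale $2k$ yields
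$$\tilde\phi\le\phi_{2k}+2C_\rho\,\mathbf T_{2k}\chi(\cdot-k^{2/3}).$$
By (5.1) and (4.2),
$$\Pi_k(\phi_k)=\Pi_{2k}(\tilde\phi)\le\Pi_{2k}(\phi_{2k})+CC_\rho\,e^{-\alpha k^{2/3}/2}.$$
Iterate from $k=r$ until $k\in(\delta n/2,\delta n]$. The sum of the error terms tends to zero as $r\to\infty$.

At the last scale take $\theta=\vartheta_{n-k+1}$. By Lemma 2.1, Markov's inequality and Lemma 3.1(c),
$$\log\sum_{|u|=n-k}e^{\theta V(u)}\le\theta v_n-K_k(\theta)+B\rho k/3+O_{\mathbb P}(1).$$
Since $E_{2k}(\theta)\ge2B\rho k$, (5.2) shows that $\sum_{|u|=n-k}\phi_k(V(u)-m_n)\to0$ in probability. Hence $\Pi_k(\phi_k)\to0$. ∎

Let $\Psi$ consist of the translates of $\chi$ and of the functions $1-e^{-f}$, where $f\not\equiv0$ is continuous, non-decreasing, zero near $-\infty$ and constant near $+\infty$. Write $\Pi_r^\varepsilon(\phi)=\Pi_r(\mathbf 1_{U_r(\varepsilon)}\phi)$. We write $\bar o(1)$ for an error that vanishes when $n\to\infty$ and then $r\to\infty$.

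**Corollary 5.2.** *For $\psi\in\Psi$, $\eta>0$ and small $\varepsilon>0$,*
$$\Pi_r^\varepsilon(T^r\psi^{-\eta})-\bar o(1)\le\Pi_0(\psi)\le\Pi_r^\varepsilon(T^r\psi^{\eta})+\bar o(1).$$

*Proof.* Since $\psi\le\chi^z$ for some $z$, Proposition 5.1 gives $\Pi_0(\psi)=\Pi_r^\varepsilon(\mathbf T_r\psi)+\bar o(1)$.

By (E), for fixed $r$ the monotone functions $\mathbf T_r\psi$ converge to $T^r\psi$ at its continuity points. For large $r$, Lemma 2.2 with tilt $b$ shows that $T^r\psi^{-\eta}$ is bounded away from zero on the compact set $U_r(2\varepsilon)$. So for each $\zeta>0$ and large $n$,
$$(1+\zeta)^{-1}T^r\psi^{-\eta}\le\mathbf T_r\psi\le(1+\zeta)T^r\psi^\eta\quad\text{on }U_r(2\varepsilon).\tag{5.4}$$
Now use (5.1). ∎

## 6. The decoration

For $\psi\in\Psi$ put
$$\mathcal C(\psi)=\int\beta e^{-\beta x}\,\mathbb E\Big[1-\prod_{d\in\mathcal D}(1-\psi(x+d))\Big]dx\in(0,\infty).$$
Then $\mathcal C(\chi)=1$ and $\mathcal C(\psi^y)=e^{\beta y}\mathcal C(\psi)$.

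**Proposition 6.1.** *If $\psi,\tilde\psi\in\Psi$ and $\mathcal C(\psi)=\mathcal C(\tilde\psi)$, then*
$$\lim_{\varepsilon\to0}\limsup_{r\to\infty}\limsup_{n\to\infty}\big|\Pi_r^\varepsilon(T^r\psi)-\Pi_r^\varepsilon(T^r\tilde\psi)\big|=0.$$

**Proof of Theorem 1.3, given Proposition 6.1.** Let $\psi=1-e^{-f}\in\Psi$, and choose $y$ with $e^{\beta y}=\mathcal C(\psi)$. Corollary 5.2 and Proposition 6.1 give, for each $\eta>0$,
$$\Pi_0(\chi^{y-2\eta})-o(1)\le\Pi_0(\psi)\le\Pi_0(\chi^{y+2\eta})+o(1).$$
By Proposition 4.3 and continuity of $F$,
$$\mathbb E\,e^{-\sum_{|u|=n}f(V(u)-m_n)}\to F(-y)=\mathbb E\,e^{-W\mathcal C(\psi)^{\alpha/\beta}}=\mathbb E\,e^{-W^{\beta/\alpha}\,\Xi\,\mathcal C(\psi)}.$$
This is the Laplace functional of $\mathcal E$, which has finitely many points in each right half-line. Convergence of Laplace functionals for these $f$ is equivalent to joint convergence of the point process and its maximum [BBCM, Lemma 4.4]. ∎

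### 6.1 Proof of Proposition 6.1 when $\beta>\theta_+^*$

By (5.1), it suffices to prove that
$$T^r\psi(x_r)/T^r\chi(x_r)\to\mathcal C(\psi)\quad\text{whenever }-x_r/r\to\kappa'(\beta).\tag{6.1}$$
Define $\theta=\theta_r\to\beta$ by $\kappa'(\theta)=-x_r/r$, and put $N_r=e^{\theta x_r+r\kappa(\theta)}/\sqrt{2\pi r\kappa''(\theta)}$. For fixed $s$, the function $T^s\psi(y)$ is monotone and at most $\min(1,C_se^{by})$. So (2.2) and (K6) give
$$L^{r-s}T^s\psi(x_r)/N_r\to e^{-s\kappa(\beta)}\int e^{-\beta y}\,T^s\psi(y)\,dy.$$
Since $T\le L$, the right side decreases in $s$ to a limit $c(\psi)$.

Put $d_k=(L-T)T^k\psi$, so that
$$L^{r-s}T^s\psi-T^r\psi=\sum_{k=s}^{r-1}L^{r-k-1}d_k.$$
Choose $q\in(1,2]$ with $\beta/q>\theta_+^*$. Since $\kappa(\tau)/\tau$ is strictly increasing for $\tau>\theta_+^*$, we have $q\kappa(\beta/q)<\kappa(\beta)$. For $\tau\in\Theta$ we have $T^k\psi(y)\le Ce^{\tau y+k\kappa(\tau)}$, so (2.1) gives $d_k(y)\le Ce^{q\tau y+qk\kappa(\tau)}$. Taking $q\tau$ slightly above and slightly below $\beta$, we obtain
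$$e^{-\theta y-k\kappa(\theta)}d_k(y)\le Ce^{-ck-c|y|}\quad\text{for }\theta\text{ near }\beta.$$
By (2.2) and (K6),
$$\sum_{k=s}^{r-1}L^{r-k-1}d_k(x_r)\le CN_r\sum_{k=s}^{r-1}e^{-ck}\sqrt{\frac r{r-k}}\le CN_re^{-cs/2}.$$
Hence $T^r\psi(x_r)/N_r\to c(\psi)$, for every such sequence $(x_r)$.

Now take $x_r=-r\kappa'(\beta)$. By (K3), $c(\chi)>0$, and $c(\psi)/c(\chi)=\mathcal C(\psi)$ whenever $\psi$ vanishes on $(-\infty,0]$. Both sides scale in the same way under translation, so (6.1) holds for all $\psi\in\Psi$. ∎

### 6.2 Proof of Proposition 6.1 when $\beta=\theta_+^*$

Apply the map $\ell\mapsto\beta\ell-\kappa(\beta)$ to all displacements in all generations. This preserves the hypotheses, with a different class $\mathcal R$. So we may assume
$$\beta=1,\qquad\kappa(1)=\kappa'(1)=0.$$
Put $\sigma^2=\kappa''(1)$, $\lambda_r=\frac32\log r$ and $\Phi(x)=1-\mathbb E\exp(-C_*Ze^x)$. By (K1) and (K2), for $\psi\in\Psi$,
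$$T^r\psi(\lambda_r+x)\to\Phi(x+\log\mathcal C(\psi)),\qquad T^r\psi(\lambda_r-y)\le C(1+y)e^{-y}\quad(y\ge0).\tag{6.2}$$

The first lemma controls generation $n-r$ by letting it evolve for an arbitrary time $s$.

**Lemma 6.2.** *There is a constant $C$ such that, for all integers $r,s\ge0$ and all $y\in\mathbb R$,*
$$\limsup_{n\to\infty}\Pi_r(T^s\chi^{-y})\le Ce^{-\alpha y/2}.$$

*Proof.* We first show that
$$T^{R-1}\chi(x_R)/T^R\chi(x_R)\to1\quad\text{whenever }x_R=o(R).\tag{6.3}$$
Along subsequences where the denominator is bounded away from zero, this follows from (6.2), in which the convergence is uniform in $x$. Suppose instead that the denominator tends to zero. It is at least $e^{-o(R)}$, by Lemma 2.2 with a constant tilt slightly above $1$. The homogeneous walk satisfies (E) and (L) with $\vartheta_j=1$. So Proposition 4.1 and Lemma 4.2, with $g_{R,j}=T^{R-j}\chi(x_R+\cdot)$, give (6.3).

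Now fix $r,s$, and replace the last $r$ laws by $s$ copies of $\mathcal L_+$. We use primes for the modified walk. Then
$$\Pi_r(T^s\chi^{-y})=\mathbb P(M_n'>m_n+y).$$
The modified walk satisfies (E). It also satisfies (L), with $\vartheta$ continued by a constant. The upper bound in (L) is Lemma 2.1. For the lower bound, Propositions 4.3 and 5.1 show that for large fixed $R\ge r$, generation $n-R$ meets $m_n+U_R(1)$ with probability close to one. Following one line of descent gives $M_n'\ge m_n-O_{\mathbb P}(1)$.

So Sections 4 and 5 apply to the modified walk, with its own centring $m_n'$ and the same $F$. Fix $\eta>0$ and put $R'=R-r+s$. By (6.3), if $\varepsilon$ is small and $R$ is large, then $T^{R'}\chi^\eta\le(1+\eta)T^R\chi^\eta$ on $U_{R'}(\varepsilon)$. By (5.4), for large $n$ this is at most $(1+\eta)^2\mathbf T_R\chi^{2\eta}$, where $\mathbf T_R$ belongs to the original walk.

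The two walks agree up to generation $n-R$. Corollary 5.2 for the modified walk and (5.1) therefore give
$$1-F(0)\le(1+\eta)^2\liminf_n\mathbb P(M_n>m_n'-2\eta).$$
Since $\eta$ is arbitrary and $F$ is strictly increasing, $\limsup_n(m_n'-m_n)\le0$. Hence
$$\limsup_n\mathbb P(M_n'>m_n+y)\le1-F(y)\le Ce^{-\alpha y/2},$$
where the last bound comes from (4.2) and does not depend on $r,s$. ∎

**Lemma 6.3.** *Let $g_r(x)=e^{-x}T^r\psi(x)$ and $\tilde g_r(x)=e^{-x}T^r\tilde\psi(x)$, where $\psi,\tilde\psi\in\Psi$ and $\mathcal C(\psi)=\mathcal C(\tilde\psi)$. Then, as $r\to\infty$,*
$$g_r(x)\le Cr/x^4\ \text{ for all }x\ne0,\qquad\sup_x|g_r(x)-\tilde g_r(x)|=o(1/r).$$

*Proof.* Let $Pg(x)=\mathbb E_1g(x+S_1)$. The walk $S$ is centred under $\mathbb P_1$, with variance $\sigma^2$. By (2.2),
$$g_{r+1}=Pg_r-e_r,\qquad e_r(x):=e^{-x}(L-T)T^r\psi(x)\ge0.$$
By (6.2), $T^r\psi(\lambda_r+x)\le C\min(1,e^{3x/4})$. So (2.1) and dominated convergence give
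$$e_r(\lambda_r+x)\le Cr^{-3/2}e^{-|x|/2},\qquad r^{3/2}\int e_r\to\bar K\,\mathcal C(\psi),\tag{6.4}$$
where $\bar K=\int e^{-x}(L-T)\Phi(x)\,dx\in(0,\infty)$.

*Moments.* Put $\mu_p(r)=\int x^pg_r(x)\,dx$. By (6.2), the integral of $g_r$ over $x\ge-D\sqrt r$ tends to zero for each fixed $D$. The integral over $x<-D\sqrt r$ is at most $C/D^2$, by $g_r\le P^rg_0$ and Chebyshev's inequality. So $\mu_0(r)\to0$, and therefore
$$\mu_0(r)=\sum_{k\ge r}\int e_k\sim2\bar K\,\mathcal C(\psi)\,r^{-1/2}.$$
For even $p\ge2$, expanding $\mathbb E_1(x-S_1)^p$ gives
$$\mu_p(r+1)-\mu_p(r)=\binom p2\sigma^2\mu_{p-2}(r)+O\Big(\sum_{i=0}^{p-3}\int|x|^ig_r\Big)+O(r^{-3/2}\log^pr).$$
We argue by induction on $p$, bounding odd absolute moments by Cauchy–Schwarz. This gives
$$\mu_p(r)\sim2\bar K\,\mathcal C(\psi)\,(2\sigma^2)^{p/2}\,(p/2)!\;r^{(p-1)/2}.$$

Consider the measures $\nu_r(d\xi)=r\,g_r(\sqrt r\,\xi)\,d\xi$. Their images under $\xi\mapsto\xi^2$ have moments converging to those of a multiple of an exponential law. Also $\nu_r([0,\infty))\to0$, by (6.2). So $\nu_r$ converges weakly to a finite measure that depends on $\psi$ only through $\mathcal C(\psi)$.

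*The first bound.* Since $e^xg_r(x)$ is non-decreasing, for $x\in(y,y+\zeta]$ we have
$$\frac{e^{-2\zeta}}\zeta\int_{y-\zeta}^yg_r\ \le\ g_r(x)\ \le\ \frac{e^{2\zeta}}\zeta\int_{y+\zeta}^{y+2\zeta}g_r.\tag{6.5}$$
Moreover,
$$\mathbb P_1(S_k\in(y,y+1])\le Ck^{-1/2}(1+|y|/\sqrt k)^{-4}.$$
Indeed, one half of the walk must move by at least $|y|/2-1$; use fourth moments for that half and (K6) for the other. Take $k=\lfloor r/2\rfloor$ and use $g_r\le P^kg_{r-k}$ with (6.5):
$$(1+|x|/\sqrt r)^4g_r(x)\le Cr^{-1/2}\int(1+|y|/\sqrt r)^4g_{r-k}(y)\,dy\le C/r.$$

*The second bound.* Fix $\delta\in(0,\frac12)$ and let $k=\lfloor\delta r\rfloor$. By (6.4) and (K6),
$$0\le P^kg_{r-k}-g_r=\sum_{j=r-k}^{r-1}P^{r-1-j}e_j\le C\sqrt\delta/r.$$
By (K6), (6.5) with $\zeta$ arbitrarily small, and $\mu_0(r-k)=O(r^{-1/2})$,
$$P^kg_{r-k}(x)=\int\varphi_{k\sigma^2}(y-x)g_{r-k}(y)\,dy+o(1/r)$$
uniformly in $x$. After rescaling by $\sqrt{r-k}$, these Gaussian kernels are uniformly bounded and uniformly Lipschitz. The measures $\nu_{r-k}$ for $\psi$ and $\tilde\psi$ have the same weak limit, so the two Gaussian integrals differ by $o(1/r)$, uniformly in $x$. Thus $\limsup_r r\sup_x|g_r-\tilde g_r|\le C\sqrt\delta$. Let $\delta\to0$. ∎

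**End of the proof of Proposition 6.1.** We dominate $\Delta_r=|T^r\psi-T^r\tilde\psi|$ by functions to which Lemma 6.2 applies. Fix $i_0\ge1$ and put $\delta=2^{-i_0}$. For $i\ge-i_0$ put
$$R_i=2^i\sqrt r,\qquad t_i=\delta\,2^{-|i|},\qquad s_i=\lceil R_i^2\rceil.$$
Below, $r$ is large depending on $\delta$, and $C$ does not depend on $\delta$.

For $x\in[-2R_i,-R_i]$, Lemma 6.3 gives $\Delta_r(x)\le Ct_iR_i^{-2}e^x$. Here we use its first bound for $i\ge i_0$, and its second for the finitely many other $i$. For such $x$, the number $y=\lambda_{s_i}-x-\log t_i$ lies in $[R_i,4\sqrt{s_i}]$. The lower bound in (K2) gives $T^{s_i}\chi(x+\log t_i)\ge ct_iR_i^{-2}e^x$. Hence
$$\Delta_r(x)\le C\,T^{s_i}\chi(x+\log t_i)\quad\text{on }[-2R_i,-R_i].$$

For $x\ge-\delta\sqrt r$, put $s=\lceil\delta^2r\rceil$ and $y=\lambda_r-x\le4\sqrt s$. Comparing (6.2) with the lower bound in (K2), and using monotonicity when $y<0$, gives
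$$\Delta_r(x)\le C\,T^s\chi(\lambda_s-y)\le C\,T^s\chi(x+\log\delta).$$

Only finitely many of these regions meet $U_r(\varepsilon)$. By (5.1) and Lemma 6.2,
$$\limsup_n\Pi_r^\varepsilon(\Delta_r)\le C\delta^{\alpha/2}+C\sum_it_i^{\alpha/2}\le C\delta^{\alpha/2}.$$
Finally, $|\Pi_r^\varepsilon(T^r\psi)-\Pi_r^\varepsilon(T^r\tilde\psi)|\le\Pi_r^\varepsilon(\Delta_r)$ by (5.1), and $\delta$ is arbitrarily small. This completes the proof of Proposition 6.1, and hence of Theorem 1.3. ∎

## 7. Proofs of Theorems 1.1 and 1.2

It remains to verify (L). The optimisation problem below is a discrete form of those in [BK, M1, M2].

**Proof of Theorem 1.1.** Let $(\vartheta_j)$ minimise $\sum_j\kappa_j(\vartheta_j)/\vartheta_j$ over non-decreasing sequences in $\Theta$, and let $v_n$ be the minimum. The partial derivatives are $h_j(\vartheta_j)/\vartheta_j^2$. Truncation therefore shows that all $\vartheta_j$ lie in $[a+c_0,b-c_0]$.

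Let $[p,q]$ be a maximal block on which $\vartheta_j$ equals a constant $\theta$. We may lower an initial segment of the block, or raise a final segment. So
$$\sum_{j=p}^kh_j(\theta)\le0\le\sum_{j=k}^qh_j(\theta)\qquad(p\le k\le q).$$
In particular each block sum vanishes. Consequently
$$\sum_{j\le k}h_j(\vartheta_j)\le0\le\sum_{j\ge k}h_j(\vartheta_j)\ \text{ for all }k,\qquad\sum_j\kappa_j'(\vartheta_j)=v_n.$$
Since each $h_j$ is increasing, it follows that $\vartheta_1=\alpha_n\le\theta_1^*$ and $\vartheta_n=\beta_n\ge\theta_n^*$. Thus $\alpha,\beta$ satisfy the constraints of Section 1.2.

Let $j_n=o(n)$. If $j_n$ is in the first block, then $\vartheta_{j_n}=\alpha_n$. Along a subsequence where it is not, the first block has length $o(n)$, so $\alpha_n\to\theta_-^*$. In that case $\alpha_n\le\vartheta_{j_n}\le\theta_p^*\to\theta_-^*$, where $p\le j_n$ starts the block of $j_n$. In both cases $\vartheta_{j_n}\to\alpha$. The final end is symmetric.

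Lemma 2.1 gives $M_n\le v_n+O_{\mathbb P}(1)$. For the lower bound, apply Lemma 2.2 with tilts $\vartheta_j-\varepsilon$, for which $H_k\le-c\varepsilon k$. It gives
$$\mathbb P(M_n\ge v_n-C\varepsilon n)\ge c_\varepsilon>0,$$
with constants that are the same for every finite sequence of laws in $\mathcal R$.

Apply this bound to the independent subtrees rooted in a fixed generation $j$. Their optimal value is at least $v_n-Cj$. If $N_j$ is the size of generation $j$ for the homogeneous law $\mathcal L_-$, we get
$$\limsup_n\mathbb P(M_n<v_n-2C\varepsilon n)\le\mathbb E(1-c_\varepsilon)^{N_j}.$$
This tends to zero as $j\to\infty$. So (L) holds, and Theorem 1.3 applies. ∎

**Proof of Theorem 1.2.** Take $t=n$ for the CREM, and any sequence $t=t_n\in(n-1,n]$ for BBM. Observed at the times $jt/n$, the model is a branching random walk with
$$\kappa_j(\theta)=\frac{\omega t}n+\frac{\theta^2t}2\Big(A\big(\tfrac jn\big)-A\big(\tfrac{j-1}n\big)\Big).$$
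The assumptions on $A$ give (E), for $\Theta$ large and $c_0$ small. They also give
$$A'(0)\le\hat A'(0)<\infty,\qquad 0<\hat A'(1)\le A'(1).$$
So $\alpha\le\theta_-^*$ and $\beta\ge\theta_+^*$.

Let $A_n$ be the least concave majorant of the points $(j/n,A(j/n))$. Its slopes lie in $[\hat A'(1),\hat A'(0)]$. Since $A$ is monotone, $A_n\le\hat A\le A_n+C/n$. By concavity, $A_n'\to\hat A'$ almost everywhere.

Let $\vartheta_j$ be the value of $\sqrt{2\omega/A_n'}$ on $(\frac{j-1}n,\frac jn)$. This sequence is non-decreasing. By the slope bounds and the convergence of $A_n'$, it has the limits $\alpha$ and $\beta$ required in (L). It changes only at grid points where $A_n=A$, so
$$v_n=t\int_0^1\sqrt{2\omega A_n'}=t\int_0^1\sqrt{2\omega\hat A'}+o(t).$$

Lemma 2.1 gives the upper bound in (L). By Slepian's inequality, applied conditionally on the tree, the maximum for $A$ stochastically dominates the maximum for $\hat A$. For $\hat A$, all the laws lie in $\mathcal R$ and the sequence $(\theta_j^*)$ is non-decreasing, so it is the minimiser in the preceding proof. That proof shows that the maximum for $\hat A$ is $t\int_0^1\sqrt{2\omega\hat A'}+o_{\mathbb P}(t)$. Hence (L) holds, and Theorem 1.3 applies along every such sequence $t_n$. ∎

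## References

[Ai] E. Aïdékon, Convergence in law of the minimum of a branching random walk, *Ann. Probab.* 41 (2013).

[ABGH] A. Alban, A. Bovier, A. Gros, L. Hartung, From 1 to infinity: the log-correction for the maximum of variable-speed branching Brownian motion, arXiv:2405.03580.

[ABM] G. Alsmeyer, J. D. Biggins, M. Meiners, The functional equation of the smoothing transform, *Ann. Probab.* 40 (2012).

[BBCM] J. Berestycki, É. Brunet, A. Cortines, B. Mallein, A simple backward construction of branching Brownian motion with large displacement and applications, *Ann. Inst. H. Poincaré Probab. Statist.* 58 (2022).

[BBD] J. Berestycki, É. Brunet, B. Derrida, Exact solution and precise asymptotics of a Fisher–KPP type front, arXiv:1705.08416.

[Bi] J. D. Biggins, Martingale convergence in the branching random walk, *J. Appl. Probab.* 14 (1977).

[BH1] A. Bovier, L. Hartung, The extremal process of two-speed branching Brownian motion, *Electron. J. Probab.* 19 (2014).

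[BH2] A. Bovier, L. Hartung, Variable speed branching Brownian motion 1. Extremal processes in the weak correlation regime, *ALEA* 12 (2015).

[BK] A. Bovier, I. Kurkova, Derrida's generalized random energy models 2: models with continuous hierarchies, *Ann. Inst. H. Poincaré Probab. Statist.* 40 (2004).

[BZ] M. Bramson, O. Zeitouni, Tightness for a family of recursion equations, *Ann. Probab.* 37 (2009).

[CL] L. Chataignier, L. Luo, Upper moderate deviation probabilities for the maximum of a branching random walk, arXiv:2601.08766.

[CGS] X. Chen, C. Garban, A. Shekhar, The fixed points of branching Brownian motion, *Probab. Theory Related Fields* 185 (2023).

[De] J. Deny, Sur l'équation de convolution $\mu=\mu*\sigma$, *Séminaire Brelot–Choquet–Deny* 4 (1959–60).

[Fa] M. Fang, Tightness for maxima of generalized branching random walks, *J. Appl. Probab.* 49 (2012).

[FZ] M. Fang, O. Zeitouni, Slowdown for time inhomogeneous branching Brownian motion, *J. Stat. Phys.* 149 (2012).

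[Hu] Y. Hu, How big is the minimum of a branching random walk?, *Ann. Inst. H. Poincaré Probab. Statist.* 52 (2016).

[L1] L. Luo, Precise upper deviation estimates for the maximum of a branching random walk, arXiv:2403.03687.

[L2] L. Luo, The extremal process of two-speed branching random walk, arXiv preprint (March 2025).

[Mad] T. Madaule, Convergence in law for the branching random walk seen from its tip, *J. Theoret. Probab.* 30 (2017).

[MZ] P. Maillard, O. Zeitouni, Slowdown in branching Brownian motion with inhomogeneous variance, *Ann. Inst. H. Poincaré Probab. Statist.* 52 (2016).

[M1] B. Mallein, Maximal displacement in a branching random walk through interfaces, *Electron. J. Probab.* 20 (2015).

[M2] B. Mallein, Maximal displacement of a branching random walk in time-inhomogeneous environment, *Stochastic Process. Appl.* 125 (2015).

[M3] B. Mallein, Asymptotic of the maximal displacement in a branching random walk, arXiv:1605.08292.

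[St] C. Stone, On local and ratio limit theorems, *Proc. Fifth Berkeley Symp. Math. Statist. Probab.*, Vol. II, Part 2 (1967).
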